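\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheoremstyle{upright}{10pt}{10pt}{}{}{\bfseries}{:}{ }{}
\theoremstyle{upright}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\renewenvironment{proof}{\par{\bf Proof:}}{\ $\blacksquare$\par\medskip}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\renewcommand{\H}{\mathbb H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Sym}{\operatorname{Sym}}
\renewcommand{\phi}{\varphi}

\begin{document}

\begin{center}
{\LARGE\bf Finiteness of trianalytic subvarieties\\[2mm] in hyperk\"ahler geometry}
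\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\small\hspace{0.08\linewidth}
\begin{minipage}[t]{0.85\linewidth}
{\bf Abstract}\\
The trianalytic subvarieties of a hyperk\"ahler manifold are those calibrated by the powers of $\omega_I^2+\omega_J^2+\omega_K^2$. We prove that a compact manifold with holonomy $Sp(n)$ has only finitely many maximal trianalytic subvarieties. Consequently, in a very general deformation of any irreducible holomorphic symplectic manifold, all proper complex subvarieties of positive dimension lie in one proper analytic subset. We make no assumption on the deformation type or the Betti numbers. For O'Grady's tenfold we show that there are no such subvarieties.
\end{minipage}}

\tableofcontents

\section{Introduction}

The calibrations of Harvey and Lawson \cite{HL} single out distinguished minimal subvarieties in manifolds with special holonomy. Grantcharov and Verbitsky \cite{GV} described several calibrations on a hyperk\"ahler manifold $(M,I,J,K,g)$. The most symmetric ones are the normalized powers of
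\[
\Theta=\omega_I^2+\omega_J^2+\omega_K^2 .
\]
Their faces are the quaternionic subspaces, and the subvarieties they calibrate are called {\bf trianalytic}.

These subvarieties govern the complex geometry of a general hyperk\"ahler manifold. When $M$ is compact and the complex structure is very general, every complex subvariety is trianalytic \cite{V1}. Their normalizations are again compact hyperk\"ahler manifolds \cite{V4}, so they have also been considered as a possible source of new examples.

\medskip

Call an irreducible subvariety {\bf nontrivial} if it is neither a point nor $M$. The search for nontrivial subvarieties has mostly proceeded one deformation type at a time. A very general deformation of the Hilbert scheme of points on a K3 surface has none \cite{V3}. Those of generalized Kummer varieties do have some \cite{KV}, but no tori \cite{Ku}. For an arbitrary deformation type, Verbitsky described the deformations of a given trianalytic subvariety \cite{V2}. Soldatenkov and Verbitsky gave lower bounds for the second Betti numbers of subvarieties of very general manifolds, and for the dimensions of tori \cite{SV}. These general results leave open whether there can be infinitely many rigid subvarieties, of growing volume, with dense union.

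\medskip

We prove that this never happens. {\em A compact hyperk\"ahler manifold with holonomy $Sp(n)$ has only finitely many maximal nontrivial trianalytic subvarieties} (Theorem \ref{main}). This holds for every such metric. It follows that {\em the nontrivial complex subvarieties of a very general irreducible holomorphic symplectic manifold all lie in one proper analytic subset} (Corollary \ref{generic}).

The same proper subset contains every connected, non-flat quaternionic submanifold of positive codimension, even one defined only in a small ball. A quaternionic germ without a flat factor always extends to a compact subvariety (Theorem \ref{nonflat}).

In Section 6 we settle a case left open in \cite{SV}, where it was shown that a subvariety of a very general deformation of O'Grady's tenfold would produce a new hyperk\"ahler manifold. We prove that {\em a very general deformation of O'Grady's tenfold has no nontrivial subvarieties} (Theorem \ref{og}).

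\medskip

Trianalytic subvarieties are totally geodesic. Our theorem is thus a Ricci-flat counterpart of the finiteness theorems in negative curvature of Bader, Fisher, Miller and Stover \cite{BFMS} and of Filip, Fisher and Lowe \cite{FFL}. As in \cite{FFL}, we use real analyticity to pass from infinitely many closed submanifolds to a continuous family of submanifolds, which need not be closed. Hyperbolic dynamics is not available here, and the rest of the argument is different.

The non-flat subvarieties are controlled by the Cheeger--Gromoll splitting theorem (Section 3). The main difficulty is the flat ones. In Section 4 we show that an infinite sequence of these forces a local product structure on a family containing infinitely many of them. In Section 5 we use recurrence, and the commutator argument from Bieberbach's theorem, to contradict maximality.

The proof gives no effective bound. We also leave open whether flat quaternionic submanifolds which do not close up must lie in a proper subvariety.

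\section{Preliminaries}

\subsection{Calibrations and trianalytic subvarieties}

Throughout the paper, $(M,I,J,K,g)$ is a compact connected hyperk\"ahler manifold of real dimension $4n$ with holonomy $Sp(n)$. Equivalently, $(M,I)$ is irreducible holomorphic symplectic. The metric is real analytic, and its curvature satisfies $R(Lx,Ly)=R(x,y)$ for each {\bf induced complex structure} $L=aI+bJ+cK$, $a^2+b^2+c^2=1$. See \cite{Bes} for background.

\begin{definition}
A closed subset of $M$ is {\bf trianalytic} if it is complex analytic for every induced complex structure. A nontrivial trianalytic subvariety is {\bf maximal} if it lies in no other nontrivial one.
\end{definition}

The smooth locus of a trianalytic subset does not depend on $L$. Hence neither do its irreducible components, and these are trianalytic.

\begin{theorem}[\cite{V1}; see also \cite{SV}]\label{verb}
A subvariety of $(M,L)$ is trianalytic if and only if its class is invariant under the group $SU(2)$ of unit quaternions. For $L$ outside a countable set, all subvarieties of $(M,L)$ are trianalytic. If $(M,I)$ is very general in its deformation space, all its subvarieties are trianalytic.
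\end{theorem}

A submanifold is {\bf quaternionic} if its tangent spaces are $\H$-invariant. A map is {\bf triholomorphic} if its differential is $\H$-linear. A bilinear map which is $\H$-linear in each argument vanishes, since $IJ=-JI$. Applied to the second fundamental form, this gives the classical fact that quaternionic submanifolds are totally geodesic.

\subsection{The Bochner formula}

\begin{definition}
A {\bf quaternionic bundle} on a hyperk\"ahler manifold $Z$ is a Euclidean bundle with a metric connection and a parallel orthogonal action of $I,J,K$, whose curvature satisfies $R(Lx,Ly)=R(x,y)$. A section $\nu$ is {\bf triholomorphic} if $\nabla\nu$ is $\H$-linear.
\end{definition}

Examples are the pullback of $TM$ by a triholomorphic map, and its parallel $\H$-invariant subbundles. We write $\Delta=\operatorname{tr}\nabla^2$.

\begin{lemma}\label{bochner}
If $\nabla\nu$ commutes with $I$, then $\Delta\nu=0$. A section with $\Delta\nu=0$ is parallel if $Z$ is compact, or if $|\nu|$ is constant.
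\end{lemma}

\begin{proof}
We have $\nabla^2_{x,x}\nu+\nabla^2_{Ix,Ix}\nu=IR(Ix,x)\nu$. The sum of $R(Ix_a,x_a)$ over an orthonormal basis changes sign when $x_a$ is replaced by $Jx_a$, so it is zero. The second assertion follows from $\Delta|\nu|^2=2|\nabla\nu|^2$.
\end{proof}

\begin{lemma}\label{torus}
Let $N$ be a quaternionic bundle on a torus $\H^k/\Lambda$. Let $\mathcal S$ be a finite-dimensional $\Lambda$-invariant real vector space of triholomorphic sections of its pullback to $\H^k$. Then every $\nu\in\mathcal S$ satisfies $\nabla^2\nu=0$, and $\nabla_x\nu\in\mathcal S$ for each constant vector field $x$.
\end{lemma}

\begin{proof}
Let $N_0\subset N$ be spanned by the sections which are parallel on $\H^k$, and let $N_1=N_0^\perp$. We first show that $\mathcal S$ takes values in $N_0$.

Otherwise the $I$-complex span of the $N_1$-components contains a common eigenvector $s\ne0$ of $\Lambda$. Then $|s|^2e^{-\ell}$ is $\Lambda$-periodic for some real linear function $\ell$. Where $s\neq0$, write $\nabla s=\alpha\otimes s+\beta$, with $\beta\perp\C s$ and $\alpha$ of type $(1,0)$. By Lemma \ref{bochner},
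\[
\Delta(\log|s|^2-\ell)=2|\beta|^2/|s|^2\geq0 .
\]
The maximum principle shows that $\log|s|^2-\ell$ is constant and $\beta=0$. Since $2\operatorname{Re}\alpha=d\ell$, the form $\alpha$ is constant. Thus $e^{-\int\alpha}s$ is a parallel section of $N_1$, which is absurd.

So $\nu\in\mathcal S$ is a map from $\H^k$ to the space of parallel sections, with $\H$-linear differential. Its second derivative is $\H$-linear in each argument, hence zero. On affine maps, $\lambda\in\Lambda$ acts by the product of two commuting operators: an orthogonal transformation of the values, and the unipotent operator $\nu\mapsto\nu+\nabla_\lambda\nu$. This is its Jordan decomposition, so both factors preserve $\mathcal S$. Finally, $\Lambda$ spans $\H^k$ over $\R$.
\end{proof}

Triholomorphic sections arise as follows. Let $f:X\to M$ be a smooth map, and $\cF$ a foliation on $X$ which $f_*$ maps isomorphically onto an $\H$-invariant subbundle $F\subset f^*TM$. We identify $\cF$ with $F$, and put $N=F^\perp$. For $v\in TX$ and a section $x$ of $F$, define
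\begin{equation}\label{nuA}
\nu(v)=(f_*v)^N,\qquad A(v)x=(\nabla_vx)^N .
\end{equation}
Both are tensors on $Q=TX/\cF$, and $A(v):F\to N$ is $\H$-linear. Along the leaves, $Q$ has the flat Bott connection, given by the Lie bracket. Since $\nabla$ has no torsion,
\begin{equation}\label{var}
\nabla_x\nu(v)=A(v)x\qquad\text{if $v$ is Bott-parallel along a leaf.}
\end{equation}
Therefore these {\bf variation fields} $\nu(v)$ are triholomorphic, and harmonic.

\subsection{Subanalytic sets}

We call a set or a tensor field {\bf definable} if it is globally subanalytic. In a compact analytic manifold, the definable sets are the subanalytic ones. Definability is preserved by first-order constructions, including differentiation, kernels, images and orthogonal projections. We use the following facts; see \cite{BM,DM} for the first three and \cite{Kur} for the last.
\begin{description}
\item[(S1)] A definable set has finitely many connected components. The points where it is an analytic submanifold of top dimension form a definable subset, whose complement has smaller dimension.
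\item[(S2)] Any two points of a given compact connected definable set are joined in it by a piecewise analytic path of uniformly bounded length.
\item[(S3)] A definable submanifold of a compact analytic Riemannian manifold has finite volume.
\item[(S4)] If such a submanifold is connected, every sequence in it has a subsequence which is Cauchy for the intrinsic distance.
\end{description}

\section{Quaternionic submanifolds}

\subsection{Triholomorphic immersions}

The next proposition is a variant of the deformation theory in \cite{V2}.

\begin{proposition}\label{sweep}
Let $Y$ be a compact connected hyperk\"ahler manifold with $0<\dim Y<\dim M$. The union $E(Y)$ of the images of all triholomorphic isometric immersions $Y\to M$ is a proper trianalytic subset of $M$. In particular, it contains only finitely many maximal subvarieties.
\end{proposition}

\begin{proof}
Let $\mathcal D$ be the set of these immersions. They are totally geodesic, so they are determined by their 1-jets at a point, and $\mathcal D$ is compact.

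Fix $L$, and let $\phi_t$ be a smooth path of $L$-holomorphic maps with $\phi_0\in\mathcal D$. A holomorphic map of compact K\"ahler manifolds minimizes energy in its homotopy class, and every other minimizer is then holomorphic \cite{Li}. Hence each $\phi_t$ is triholomorphic. By Lemma \ref{bochner}, $\partial_t\phi_t$ is parallel, so
\begin{equation}\label{par}
\nabla_t(\phi_{t*}x)=\nabla_x\partial_t\phi_t=0\qquad(x\in TY).
\end{equation}
Thus $\phi_t\in\mathcal D$. It follows that $\mathcal D$ is a union of connected components of the Douady space of $L$-holomorphic maps. By Remmert's theorem, the image $E(Y)$ of $Y\times\mathcal D$ is $L$-analytic.

Suppose $E(Y)=M$. By Sard's theorem, the evaluation map $Y\times\mathcal D'\to M$ is somewhere a submersion, for a smooth stratum $\mathcal D'$ of $\mathcal D$. The spaces $\phi_*TY$ form a subbundle of the pullback of $TM$. It is parallel along $Y$, and also along $\mathcal D'$ by \eqref{par}. A local section of the submersion gives a nontrivial parallel distribution on an open subset of $M$. This is impossible, because the local holonomy of the analytic metric $g$ is $Sp(n)$.

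A maximal subvariety in $E(Y)$ is one of its irreducible components.
\end{proof}

\subsection{The space of leaves}

For $0<k<n$, let $f:\Gr_k\to M$ be the bundle of quaternionic $k$-dimensional subspaces of $TM$, with its natural metric. Let $\cG_k\subset\Gr_k$ consist of the tangent spaces to germs of quaternionic submanifolds.

Fix $r_0$ smaller than the injectivity radius of $M$. By analyticity, $V\in\cG_k$ if and only if the exponential image of the $r_0$-ball in $V$ is quaternionic. Hence $\cG_k$ is compact and definable. The tangent spaces of this image form the {\bf plaque} of $V$.

The plaques fit together into {\bf leaves}. Each leaf is a complete connected hyperk\"ahler manifold, and $f$ restricts to a triholomorphic isometric immersion on it. A union of leaves is called {\bf saturated}.

Let $S\subset\Gr_k$ be a small analytic transversal to a plaque. Parallel transport of each $s\in S$ along short geodesics tangent to $s$ gives an analytic chart $B\times S$ of $\Gr_k$, with $B\subset\H^k$ a ball. In this chart $\cG_k=B\times(S\cap\cG_k)$, and its slices $B\times\{s\}$ are open in leaves. In particular, the regular locus of a saturated set is saturated, and a saturated analytic submanifold is analytically foliated.

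The following is a form of Verbitsky's desingularization theorem \cite{V4}.

\begin{lemma}\label{compactleaf}
Every nontrivial trianalytic subvariety $W$ is the image of a compact leaf.
\end{lemma}

\begin{proof}
Let $Z$ be the leaf through the tangent space at a smooth point. By analytic continuation, $f(Z)\subset W$. The map $f|_Z$ is injective over the smooth locus of $W$, so $Z$ has finite volume. The volumes of plaques are bounded below, so $Z$ is compact. Then $f(Z)$ is analytic, and equals $W$.
\end{proof}

\subsection{Leaves which are not flat}

The first step in the next proof is familiar for totally geodesic foliations \cite{BH}.

\begin{proposition}\label{covers}
The leaves in one connected component of $\cG_k$ have isomorphic universal covers. These have the form $\H^j\times Y$, with $Y$ compact.
\end{proposition}

\begin{proof}
A smooth path $V_t$ in $\cG_k$ gives a smooth family $\phi_t:B\to M$ of quaternionic embeddings of a ball. For a short time, and on a smaller ball, we can reparametrize so that $\partial_t\phi_t$ is normal. Its covariant derivatives along $B$ are then normal too, so $\phi_t^*g$ and $\phi_t^*\omega_L$ are constant. The resulting local isomorphisms of complete analytic manifolds extend to their universal covers.

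When the covers are identified in this way, the base point $V_t$ moves with the tangential component of the velocity of $f(V_t)$. So it travels a distance at most the length of the path.

By (S2), all leaves of the component have the same universal cover $\tilde Z$. Take $z,z'\in\tilde Z$, and join their images in $\cG_k$ by a path of length at most $C$, the bound from (S2). We obtain an isometry of $\tilde Z$ which moves $z$ to within distance $C$ of $z'$. Thus the isometry group acts cocompactly.

Since $\tilde Z$ is Ricci-flat, it splits as $\R^m\times Y$, where $Y$ contains no line \cite{CG}. Isometries preserve this splitting. A noncompact complete manifold with cocompact isometry group contains a line, so $Y$ is compact. The parallel vector fields form an $\H$-module, so the splitting is hyperk\"ahler.
\end{proof}

\begin{theorem}\label{nonflat}
There is a proper trianalytic subset $E_0\subset M$ containing every connected non-flat quaternionic submanifold of positive codimension. If such a submanifold has no local flat factor, it lies in a compact trianalytic subvariety of the same dimension.
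\end{theorem}

\begin{proof}
By (S1), only finitely many manifolds $Y$ occur in Proposition \ref{covers}. Let $E_0$ be the union of the sets $E(Y)$ over those of positive dimension. The image of a non-flat leaf is swept out by the images of the slices $\{x\}\times Y$, so it lies in $E_0$. If $j=0$, the leaf is compact.
\end{proof}

\section{Families of flat leaves}

In this section $Z_1,Z_2,\dots\subset\cG_k$ is an infinite sequence of distinct compact flat leaves. By Bieberbach's theorem, each of them is covered by a torus.

\subsection{A minimal family}

Choose a saturated definable set $X\subset\cG_k$ which contains infinitely many $Z_i$, and has the smallest dimension among such sets. A saturated definable subset of smaller dimension contains only finitely many $Z_i$. We may remove such a closed subset and pass to a connected component containing infinitely many $Z_i$. We call this {\bf shrinking} $X$.

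By (S1), we may assume that $X$ is a connected analytic submanifold. We discard the $Z_i$ outside $X$, and denote the foliation by $\cF$. All its leaves are flat, by Proposition \ref{covers}.

\begin{lemma}\label{principle}
(i) A definable analytic tensor field on $X$ which vanishes on all the $Z_i$ is zero.

(ii) Let $T$ be a definable analytic section of a Euclidean bundle with a definable analytic metric connection along $\cF$. If $\nabla^2T=0$ along $\cF$, then $\nabla T=0$ along $\cF$.
\end{lemma}

\begin{proof}
The points on whose plaques the tensor vanishes form a definable set. By analyticity, it is saturated. It contains the $Z_i$, so it has the dimension of $X$, and (i) follows. In (ii), integration by parts gives $\nabla T=0$ on each $Z_i$, and we apply (i).
\end{proof}

\subsection{Variation fields}

Consider the tensors \eqref{nuA} for $f:X\to M$. The pair $(\nu,A)$ is injective on $Q$, because $X$ is a submanifold of $\Gr_k$. The metric induced on $X$ is
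\[
G=f^*g+h,\qquad h(v,w)=\langle A(v),A(w)\rangle .
\]

\begin{proposition}\label{affine}
After shrinking $X$, the following hold.
\begin{description}
\item[(i)] If $v$ is Bott-parallel along a leaf, then $A(v)$ is parallel along it. Moreover, $R(x,y)f_*v=0$ for all $x,y\in F$ and $v\in TX$.
\item[(ii)] $\cV=\ker A\subset TX$ is a subbundle, $f_*$ is injective on it, and $f_*\cV$ is parallel along $\cF$. The image of each $A(v)$ lies in $f_*\cV$.
\item[(iii)] $\cV$ is integrable.
\end{description}
\end{proposition}

\begin{proof}
On the universal cover of $Z_i$, the variation fields form a space $\mathcal S$ as in Lemma \ref{torus}. By \eqref{var}, $\nabla A=0$ along $Z_i$. By Lemma \ref{principle}, this holds along every leaf. Thus $\nabla^2\nu(v)=0$, and $R(x,y)\nu(v)=0$. Since the leaves are flat, this proves (i).

The rank of $A$ is now constant on leaves, and we shrink $X$ to make it constant. The bundle $Q_0=\cV/\cF$ is Bott-invariant, and its variation fields are parallel. Hence $f_*\cV=F\oplus\nu(Q_0)$ is parallel along $\cF$. The last assertion of (ii) holds on the $Z_i$ by Lemma \ref{torus}, and so on all of $X$.

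On local transversals, $Q_0$ is a distribution with a metric $|\nu|^2$, and both are preserved by the holonomy of $\cF$. The ranks of its iterated bracket distributions are therefore constant on leaves. We shrink $X$ to make them constant. Let $Q_\infty$ be the last of these distributions, which is integrable. Let $O$ be its leaf through a point $z\in Z_i$ in a transversal. Then $O$ is an equiregular sub-Riemannian manifold.

Let $\H^k/\Lambda$ cover $Z_i$. The holonomy maps of a finite set of generators of $\Lambda$ act by isometries on a small sub-Riemannian ball in $O$ centred at $z$. They lie in the isotropy group of $z$, which is compact \cite[Theorem I.4.7]{KN}. By a theorem of Capogna and Le Donne \cite{CL}, a compact group of isometries of an equiregular sub-Riemannian manifold acts smoothly and preserves a Riemannian metric.

So $\Lambda$ has bounded orbits in $T_zO$, and the variation fields of vectors $v\in T_zO$ are bounded on $\H^k$. They are affine with linear part $A(v)$, so $A(v)=0$. Thus $Q_\infty=Q_0$ at $z$, and hence everywhere.
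\end{proof}

\subsection{A parallel flat distribution}

We call $\cV$ {\bf vertical}, and its complement $\cH=\{v: f_*v\perp f_*\cV\}$ {\bf horizontal}. Let $g_V$ and $g_H$ be the restrictions of $f^*g$ to them. The forms $g_V$ and $h|_\cH$ are positive definite.

A horizontal vector field is {\bf basic} if it projects to the local leaf space of $\cV$. A section $e$ of $\cF$ is {\bf basic} if $f_*e$ is parallel along $\cV$.

Let $\nabla^F$ be the connection on $F$ obtained by orthogonal projection. Its curvature vanishes when one argument is vertical. This follows from the Gauss equation, since $A$ vanishes on $\cV$ and
\[
\langle R(f_*u,f_*v)x,y\rangle=\langle R(x,y)f_*u,f_*v\rangle=0
\qquad(x,y\in F).
\]
Consequently $\cF$ has local basic frames, and $\nabla^F_ve$ is basic when $v$ and $e$ are. Below, $e,e'$ are basic sections of $\cF$, and $v,w,v_j$ are basic horizontal fields.

A {\bf vertical tensor} is a function, or a section of a tensor product of copies of $\cV$ and $\cV^*$. Vertical and basic horizontal fields act on these by Lie derivatives. The field $e$ is parallel for $g_V$, so $\Lie_e$ agrees with the Levi-Civita derivative of $g_V$. We thus have metric connections along $\cF$ on $\cV$, on $F$, and on $(\cH,h)$. In the last two, the basic sections are parallel.

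\begin{lemma}\label{first}
We have
\[
\nabla_ef_*v=0,\qquad f_*[v,e]=\nabla_vf_*e,\qquad [e',[v,e]]=0 .
\]
Moreover, $h(v,w)$ is constant on the leaves of $\cV$.
\end{lemma}

\begin{proof}
Put $\xi=[v,e]$, a vertical field. In the identity
\[
\nabla_ef_*v=\nabla_vf_*e-f_*\xi
\]
the left side is orthogonal to $f_*\cV$, and the right side lies in it, by Proposition \ref{affine} (ii). So both vanish. Next, $f_*\xi=\nabla^F_ve+A(v)e$ is parallel along $\cF$, which gives $[e',\xi]=0$.

The expression $\Lie_vg_V$ is a tensor in $v$. Since $\Lie_eg_V=0$,
\[
\Lie_e\Lie_vg_V=-\Lie_\xi g_V,\qquad \Lie_{e'}\Lie_\xi g_V=0 .
\]
Lemma \ref{principle} (ii) gives $\Lie_\xi g_V=0$. So the bilinear form
\[
\langle\nabla_uf_*\xi,f_*u'\rangle=\langle R(f_*u,f_*v)f_*e,f_*u'\rangle
\qquad(u,u'\in\cV)
\]
is skew. It is also symmetric, by the Bianchi identity and $R(f_*u,f_*u')f_*e=0$. Hence $\xi$ is parallel for $g_V$. So is its component $A(v)e$ orthogonal to $\cF$, and the last assertion follows.
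\end{proof}

Thus $h$ descends to the local leaf spaces of $\cV$. Its Levi-Civita connection lifts to a connection on $\cH$, for which the derivative of one basic field along another is basic.

A {\bf derivative of order $r$} is a vertical tensor $\Lie_{v_1}\cdots\Lie_{v_r}T_0$, where $T_0$ is one of $e$, $g_V$, $g_H(v,w)$.

\begin{lemma}\label{all}
If $\xi$ is a derivative of a basic section of $\cF$, and $T$ is any derivative, then $\Lie_\xi T=0$.
\end{lemma}

\begin{proof}
We use induction on the sum $r$ of the two orders. For $r=0$ this follows from the definitions and Lemma \ref{first}. Differentiating the identities of total order $r-1$ gives
\[
\Lie_{[v,\xi]}T=-\Lie_\xi\Lie_vT .
\]
So it suffices to treat $\xi=e$ and $T=\Lie_vT'$, with $T'$ of order $r-1$. In this case
\begin{equation}\label{second}
\Lie_{e'}\Lie_eT=-\Lie_{e'}\Lie_{[v,e]}T'=-\Lie_{[v,e]}\Lie_{e'}T'=0 .
\end{equation}

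Define a covariant derivative $D$ in horizontal directions. On $\cV$ it is the vertical part of the Lie bracket, on $F$ it is $\nabla^F$, and on $\cH$ it is the lifted connection. Let $\iota:F\to\cV$ be the inclusion. The tensors $D^r\iota$, $D^rg_V$, $D^rg_H$ are global, analytic and definable. On basic arguments they equal the corresponding derivatives of order $r$, plus derivatives of lower order.

By \eqref{second} and the induction hypothesis, their second covariant derivatives along $\cF$ vanish. By Lemma \ref{principle} (ii), they are parallel along $\cF$. Hence $\Lie_eT=0$.
\end{proof}

\begin{proposition}\label{product}
After shrinking $X$, there is a subbundle $\cF\subset\cP\subset\cV$ such that $f_*\cP\subset f^*TM$ is $\H$-invariant, parallel and flat. Locally, $(X,G)$ is a Riemannian product $\R^m\times S$, with $\cP=T\R^m$. At $(x,s)$, the space $\cF$ is a subspace $F(s)\subset\R^m$ depending only on $s$.
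\end{proposition}

\begin{proof}
Let $\cP_r\subset\cV$ be spanned by the derivatives of order at most $r$ of basic sections of $\cF$. It is the sum of the images of $D^p\iota$, $p\leq r$, so its rank is constant on leaves. We shrink $X$ to make these ranks constant for $r\leq\dim X$. By Lemma \ref{all}, the generating fields $\xi$ commute and preserve $g_V$. So $\cP_r$ is integrable, with flat leaves.

We show by induction on the order of $\xi$ that
\begin{equation}\label{bracket}
f_*[v,\xi]=\nabla_vf_*\xi .
\end{equation}
Assume this for orders less than $r$. Then $f_*\cP_r$ is spanned by iterated covariant derivatives of the sections $f_*e$, so it is $\H$-invariant. We can therefore apply \eqref{var} to the foliation $\cP_r$.

The Bott transport in $\cV/\cP_r$ is given by the flows of the fields $\xi$, so it is isometric. By Lemma \ref{bochner}, the variation fields of vertical vectors are parallel. It follows that $f_*\cV$ is parallel along $\cP_r$. By \eqref{var}, it also follows that $f_*\cP_r$ is parallel along $\cV$.

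Along a leaf of $\cP_r$, a basic field $v$ agrees modulo $\cV$ with a Bott-parallel section. Hence $f_*v$ is the projection of a variation field to the parallel subbundle $(f_*\cV)^\perp$, and is harmonic. Its length is constant, since $\Lie_\xi(g_H(v,v))=0$. So $\nabla_\xi f_*v=0$, which is \eqref{bracket} for order $r$.

Choose $r$ with $\cP_{r+1}=\cP_r$, and put $\cP=\cP_r$. Then $f_*\cP$ is parallel along $\cH$ by \eqref{bracket}, so it is parallel on $X$. All variation fields of the flat leaves of $\cP$ are then parallel. Thus $R(f_*\xi,f_*\xi')$ annihilates $f_*TX$. By the symmetry of $R$, the bundle $f_*\cP$ is flat.

Let $\xi$ be a local section of $\cP$ with $f_*\xi$ parallel. It preserves $f^*g$, and the form $f^*g(\xi,\cdot)$ is closed. It also preserves $h$, by Lemma \ref{first}, and $h(\xi,\cdot)=0$. Hence $\xi$ is parallel for $G$, which gives the product structure. The last assertion holds because $A$ vanishes on $\cP$.
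\end{proof}

\section{The finiteness theorem}

We keep the notation of Section 4. The tensor $A$ has constant rank, so it vanishes either everywhere or nowhere.

\subsection{Parallel leaves}

\begin{proposition}\label{parallel}
If $A=0$, there is one hyperk\"ahler torus which covers infinitely many $Z_i$ by triholomorphic local isometries.
\end{proposition}

\begin{proof}
Here $\cP=\cF$. Let $\hat X\to X$ be the holonomy cover of the flat bundle $F$. A parallel quaternionic frame of $\cF$ on $\hat X$ consists of complete vector fields, and defines an isometric action of the additive group $\H^k$. The orbits over $Z_i$ are compact, since the linear holonomy of a compact flat manifold is finite.

The isometry group of a connected Riemannian manifold, complete or not, is a Lie group acting properly \cite{KN}. So the closure $T$ of the image of $\H^k$ is a compact torus.

By (S4), we can pass to a subsequence and choose points $x_i\in\hat X$ over $Z_i$ which form a Cauchy sequence. Let $x_\infty$ be its limit in the metric completion. Both the action of $T$ and the map to $M$ extend continuously to the completion. Let $T_i$ and $T_\infty$ be the stabilizers of $x_i$ and $x_\infty$.

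Any neighbourhood of $T_\infty$ contains $T_i$ for large $i$. Since $T/T_\infty$ has no small subgroups, $T_i\subset T_\infty$ for large $i$. The orbit $Tx_i$ equals $\H^kx_i$, so $\dim T/T_i=4k$.

A vector $y\in\H^k$ with $|y|<r_0$ moves the image of each $x_i$ in $M$ by exactly $|y|$. The same then holds for $x_\infty$, so $\dim T/T_\infty\geq4k$. Therefore $T_i$ and $T_\infty$ have the same identity component $T_\infty^\circ$ for large $i$. The torus $T/T_\infty^\circ$ is a quotient of $\H^k$ by a lattice, and covers all these $Z_i$.
\end{proof}

\subsection{Rotating leaves}

The commutator argument below is adapted from the proof of Bieberbach's theorem; see \cite{Bu}.

\begin{proposition}\label{rotating}
If $A\neq0$, the subvarieties $f(Z_i)$ are not maximal.
\end{proposition}

\begin{proof}
Fix $z\in Z_i$ and a product chart as in Proposition \ref{product}, with $z=(0,z)$. Let $\xi_1,\dots,\xi_m$ be the coordinate fields of $\R^m$. Define an analytic map
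\[
\Phi:\R^m\times S\to\Gr_k
\]
by parallel transport of the plane $s$ along the geodesic with initial velocity $\sum x_af_*\xi_a(s)$, for unit time. Near $(0,z)$, it is the given chart.

The leaves of $\cF$ are complete, and product charts can be continued along them. By analyticity, these continuations agree with $\Phi$. Thus $\Phi$ is a product chart of $X$ near each point $(x+y,s)$ with $(x,s)$ in the original chart and $y\in F(s)$.

Call a pair $\delta=(a,\sigma)$ a {\bf symmetry} if $a$ is a Euclidean motion of $\R^m$, $\sigma$ is a local isometry of $S$ near $z$, and $\Phi\circ\delta=\Phi$. Transition maps between product charts have this form locally. A germ of an isometry of $S$, with source and target close to $z$, extends to a fixed ball around $z$ by the exponential map. The identity $\Phi\circ\delta=\Phi$ extends by analyticity.

{\bf Step 1: symmetries from the compact leaf.} Let $F(z)/\Lambda$ be a torus covering $Z_i$. Each $\lambda\in\Lambda$ gives a symmetry
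\[
\gamma_\lambda=(x\mapsto\rho_\lambda x+\lambda,\ \sigma_\lambda),
\qquad \rho_\lambda|_{F(z)}=1,\quad \sigma_\lambda(z)=z .
\]
The map $\lambda\mapsto(\rho_\lambda,d_z\sigma_\lambda)$ is a homomorphism to a compact group.

{\bf Step 2: symmetries from recurrence.} Consider the bundle over $X$ of pairs consisting of a unit vector $\theta\in\cF$ and an orthonormal frame of $TX$. Parallel transport along the geodesic tangent to $\theta$ is a complete flow on it. In product charts this flow replaces $x$ by $x+t\theta$ and fixes the other coordinates. So it preserves the natural measure, which is finite by (S3).

Since $A\ne0$, the subspace $F(s)$ is not constant near $z$. By Poincar\'e recurrence, there is a recurrent point over some $(x_0,s)$ close to $(0,z)$, with $\theta\notin F(z)$.

A return at time $t$ gives a symmetry which takes $(x_0+t\theta,s)$ to a point near $(x_0,s)$, with differential near the identity. We obtain a sequence of symmetries $\delta=(x\mapsto\rho'x+\tau,\ \sigma')$ along which
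\begin{equation}\label{returns}
\rho'\to1,\qquad\sigma'\to\operatorname{id},\qquad\tau/|\tau|\to-\theta .
\end{equation}

{\bf Step 3: commutators.} Let $\gamma=\gamma_\lambda$ and $\rho=\rho_\lambda$. We claim that $\rho\tau=\tau$ whenever $(\rho,\sigma_\lambda)$ and $(\rho',\sigma')$ lie in a small neighbourhood of the identity, independent of $\lambda$ and $\tau$.

Put $\delta_0=\delta$ and $\delta_{l+1}=\gamma^{-1}\delta_l^{-1}\gamma\delta_l$. Write $\delta_l=(x\mapsto\rho'_lx+\tau_l,\ \sigma'_l)$. A local isometry is determined by its 1-jet. The 1-jet of a commutator is a smooth function of the two 1-jets, and is the identity if either of them is. So its distance from the identity is at most a constant times the product of their distances.

For a small enough neighbourhood, it follows that all $\delta_l$ are defined, and that $(\rho'_l,\sigma'_l)$ tends to the identity. Also
\[
|\tau_{l+1}|=|(\rho-1)\tau_l-(\rho'_l-1)\lambda| ,
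\]
so $\tau_l\to0$. Since $\Phi$ is injective near $(0,z)$, we get $\delta_l=1$ for large $l$.

If $\rho'_{l+1}$ commutes with $\rho$, then so does $\rho'_l$. Indeed, $\rho$ then commutes with $(\rho'_l)^{-1}\rho\rho'_l$. On a common eigenvector their eigenvalues agree, because $\rho'_l$ moves no unit vector to an orthogonal one. So these two operators are equal.

By descending induction, $\rho$ commutes with $\rho'$. Hence $\rho'_l=1$ and $\tau_{l+1}=\rho^{-1}(\rho-1)\tau_l$ for $l\geq1$. As $\rho$ is semisimple, $(\rho-1)\tau_1=0$. Now
\[
\rho\rho'\tau_1=(\rho-1)\tau-(\rho'-1)\lambda,\qquad\rho\lambda=\lambda .
\]
So $(\rho-1)^2\tau=0$, and the claim follows.

{\bf Step 4: the leaf moves.} By \eqref{returns} and Step 3, $\rho_\lambda\theta=\theta$ whenever $(\rho_\lambda,d_z\sigma_\lambda)$ is close to the identity. By compactness, $\Lambda'=\{\lambda:\rho_\lambda\theta=\theta\}$ has finite index in $\Lambda$.

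The map $f\circ\Phi(\cdot,z):\R^m\to M$ is a triholomorphic isometric immersion near $0$, hence everywhere. Therefore
\[
\phi_t(y)=f(\Phi(y+t\theta,z)),\qquad y\in F(z),
\]
is an analytic family of triholomorphic isometric immersions of the torus $Y=F(z)/\Lambda'$. Their images lie in one irreducible component of $E(Y)$. This component contains $f(Z_i)$, and has larger dimension because $\theta\notin F(z)$. It is not $M$, by Proposition \ref{sweep}.
\end{proof}

\subsection{Maximal subvarieties}

\begin{theorem}\label{main}
Let $M$ be a compact hyperk\"ahler manifold with holonomy $Sp(n)$. Then $M$ has only finitely many maximal trianalytic subvarieties. Their union $E\subsetneq M$ contains every nontrivial trianalytic subvariety, and every connected non-flat quaternionic submanifold of positive codimension.
\end{theorem}

\begin{proof}
By Lemma \ref{compactleaf}, each maximal subvariety is the image of a compact leaf. Those with non-flat leaves are irreducible components of the set $E_0$ of Theorem \ref{nonflat}, so they are finite in number.

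Suppose infinitely many have flat leaves. We may assume that these leaves $Z_i$ have the same dimension, and construct $X$ as in Section 4. Proposition \ref{rotating} excludes $A\ne0$. If $A=0$, Proposition \ref{parallel} places infinitely many $f(Z_i)$ in one set $E(Y)$. This contradicts Proposition \ref{sweep}.

Finally, every nontrivial trianalytic subvariety lies in a maximal one. This applies in particular to the positive-dimensional components of $E_0$.
\end{proof}

Together with Theorem \ref{verb}, this gives the following.

\begin{corollary}\label{generic}
A very general member of any deformation class of irreducible holomorphic symplectic manifolds has only finitely many maximal nontrivial complex subvarieties. For any metric as in Theorem \ref{main}, and all but countably many $L$, the union of the nontrivial subvarieties of $(M,L)$ is the proper analytic subset $E$. $\blacksquare$
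\end{corollary}

The holonomy assumption is necessary: products of hyperk\"ahler manifolds are covered by nontrivial trianalytic subvarieties.

\section{Subvarieties of O'Grady's tenfold}

\subsection{The singular model}

O'Grady's tenfold \cite{OG} has $b_2=24$ \cite{R}. It is the blow-up of a singular moduli space of sheaves on a K3 surface along its reduced singular locus. That locus is the symmetric square of the Hilbert scheme of two points on the surface.

Lehn and Sorger \cite{LS} described the local structure. Off the diagonal, the singularity is transversally $A_1$. Along the diagonal it is $\C^4\times\mathcal N$, where
\[
\mathcal N=\{b\in\mathfrak{sp}(4,\C): b^2=0\}.
\]
There the resolution is $\C^4\times T^*LG$, where $LG$ is the three-dimensional quadric of Lagrangian planes in $\C^4$. The singular locus of $\mathcal N$ is $\C^4/\pm1$. The fibre over $0$ is $LG$, and the fibre over $\pm y\ne0$ is the line of Lagrangian planes containing $y$.

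Let $\bar M$ be a very general small locally trivial deformation of this moduli space, and $\Sigma$ its singular locus. The blow-up $\pi:M\to\bar M$ of $\Sigma$ is a deformation of O'Grady's tenfold, with the same local models.

The double cover of the singular locus deforms with it, and deformations of a product of simply connected manifolds remain products. Thus $\Sigma=\Sym^2W$, where $W$ is a deformation of the Hilbert scheme. Let $\Sigma_0\cong W$ be the diagonal.

The space $\bar M$ has $b_2=23$, and its locally trivial deformations satisfy the local Torelli theorem \cite{PR,BL}. So $H^2(\bar M,\Q)$ is an irreducible Hodge structure. Its restriction to $H^2(\Sigma_0,\Q)$ is nonzero on the symplectic form, hence an isomorphism. Therefore $W$ is very general too. It has $\operatorname{Pic}W=0$, no nontrivial automorphisms \cite{Bea,HT}, and no nontrivial subvarieties \cite{V3}.

\begin{lemma}\label{sym}
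The irreducible subvarieties of $\Sigma$ of positive dimension are $\Sigma$, $\Sigma_0$, and the copies $x+W$ of $W$, for $x\in W$.
\end{lemma}

\begin{proof}
A nontrivial subvariety of $W\times W$ is either a fibre of a projection, or finite and surjective over both factors. In the second case its normalization is \'etale over $W$, because $W$ has no divisors. Since $W$ is simply connected, the subvariety is the graph of an automorphism, hence the diagonal.
\end{proof}

\subsection{Absence of subvarieties}

\begin{theorem}\label{og}
A very general deformation of O'Grady's tenfold has no nontrivial complex subvarieties.
\end{theorem}

\begin{proof}
In a family of compact K\"ahler manifolds, the locus where a given class is represented by an effective cycle is analytic. So it suffices to find one deformation without nontrivial subvarieties. By Theorem \ref{verb}, it is enough to find a hyperk\"ahler metric on $M$ without nontrivial trianalytic subvarieties.

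As the K\"ahler class varies, the Lie algebras of the groups $SU(2)$ generate an action of $\mathfrak{so}(H^2(M,\R),q)$ on cohomology by derivations \cite{LL}. Here $q$ is the Beauville--Bogomolov form. Choose a very general K\"ahler class, so that every rational $SU(2)$-invariant class is invariant under this whole Lie algebra.

Suppose there is a nontrivial trianalytic subvariety, and take one of the smallest complex dimension $d$. Let $\phi:Y\to M$ be its compact leaf. By invariance,
\[
\int_Y\phi^*\alpha^d=c\,q(\alpha)^{d/2},\qquad c>0 .
\]
Hence $\phi^*$ is injective on $H^2$, and $b_2(Y)\geq24$. In particular, $d\in\{4,6,8\}$.

Over each of $\Sigma\setminus\Sigma_0$ and $\Sigma_0$, the map $\pi$ is a bundle with rational homogeneous fibres. So the restriction of the symplectic form $\Omega$ to it is pulled back from the base.

Suppose first that $\phi(Y)\subset\pi^{-1}(\Sigma)$. Since $\phi^*\Omega$ is nondegenerate, $\pi\phi$ is generically finite. If its image is a copy of $W$, the map is \'etale, as both canonical bundles are trivial. Then $b_2(Y)=23$, a contradiction.

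If the image is $\Sigma$, the map is \'etale over $\Sigma\setminus\Sigma_0$, so $Y$ is a crepant resolution of $\Sigma$ or of $W\times W$. The first has none, because $\C^4/\pm1$ is terminal and $\Q$-factorial. In the second case $Y\cong W\times W$. Its Ricci-flat metric is a product, so the factors are trianalytic, contrary to the minimality of $d$.

Thus $\phi^*(\pi^{-1}\Sigma)$ is an effective divisor on $Y$. It is nonzero, as $\phi^*$ is injective. Let $D$ be a component. The form $\phi^*\Omega|_D$ has rank $d-2$, so $\pi\phi(D)$ has dimension $d-2$ or $d-1$. By Lemma \ref{sym}, $d=6$, and $\pi\phi(D)$ is $\Sigma_0$ or some $x+W$.

The blow-up of $\Sigma$ along $\Sigma_0$ has exceptional divisor $\mathbb P(TW)$. Consider the closure of the graph of the meromorphic map from $\pi^{-1}(\Sigma)$ to this blow-up. Over $2x\in\Sigma_0$, it is the incidence correspondence between points of $\mathbb P(T_xW)$ and the lines parametrized by $LG$.

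{\bf Case 1: $\pi\phi(D)=\Sigma_0$.} A general fibre of $\phi(D)\to\Sigma_0$ is a curve in $LG$. The corresponding lines sweep out a surface in $\mathbb P(T_xW)$, so we obtain a divisor in $\mathbb P(TW)$. Since $\operatorname{Pic}W=0$, it is given by a nonzero section of $\Sym^j\Omega^1_W$ with $j>0$. By the Bochner principle this section is parallel. But the symmetric powers of the standard representation of $Sp(4,\C)$ have no invariants.

{\bf Case 2: $\pi\phi(D)=x+W$.} Here $\phi(D)$ contains the whole $\mathbb P^1$-bundle over $(x+W)\setminus\{2x\}$. The strict transform of $x+W$ contains $\mathbb P(T_xW)$, so $\phi(D)$ contains the fibre $LG$ over $2x$. As $\phi$ is an immersion and $LG$ is smooth and simply connected, some subvariety $C\subset D$ maps isomorphically onto $LG$. It is Lagrangian in $Y$.

In the local model, the projection from $Y$ to $T^*LG$ is \'etale along $C$. Indeed, a vector in its kernel lies in the factor $\C^4$, so it is $\Omega$-orthogonal to $TC$. It is then tangent to $C$, and hence zero.

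A neighbourhood of $C$ in $Y$ is therefore the graph of a holomorphic map from a neighbourhood of the zero section of $T^*LG$ to $\C^4$. This map descends to the normal space $\mathcal N$. So $\pi\phi$ maps the part of $D$ near $C$ into a graph over $\C^4/\pm1$.

It follows that the smooth four-dimensional germ of $x+W$ at $2x$ lies in this graph. But the graph is an irreducible singular germ of dimension four. This contradiction finishes the proof.
\end{proof}

{\small
\begin{thebibliography}{BFMS}

\bibitem[BFMS]{BFMS} U. Bader, D. Fisher, N. Miller, M. Stover, {\em Arithmeticity, superrigidity, and totally geodesic submanifolds}, Ann. of Math. 193 (2021), 837--861.

\bibitem[BL]{BL} B. Bakker, C. Lehn, {\em A global Torelli theorem for singular symplectic varieties}, J. Eur. Math. Soc. 23 (2021), 949--994.

\bibitem[Bea]{Bea} A. Beauville, {\em Some remarks on K\"ahler manifolds with $c_1=0$}, Progr. Math. 39 (1983), 1--26.

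\bibitem[Bes]{Bes} A. Besse, {\em Einstein manifolds}, Springer, 1987.

\bibitem[BM]{BM} E. Bierstone, P. Milman, {\em Semianalytic and subanalytic sets}, Publ. Math. IH\'ES 67 (1988), 5--42.

\bibitem[BH]{BH} R. Blumenthal, J. Hebda, {\em De Rham decomposition theorems for foliated manifolds}, Ann. Inst. Fourier 33 (1983), 183--198.

\bibitem[Bu]{Bu} P. Buser, {\em A geometric proof of Bieberbach's theorems on crystallographic groups}, Enseign. Math. 31 (1985), 137--145.

\bibitem[CL]{CL} L. Capogna, E. Le Donne, {\em Smoothness of subRiemannian isometries}, Amer. J. Math. 138 (2016), 1439--1454.

\bibitem[CG]{CG} J. Cheeger, D. Gromoll, {\em The splitting theorem for manifolds of nonnegative Ricci curvature}, J. Differential Geom. 6 (1971), 119--128.

\bibitem[DM]{DM} L. van den Dries, C. Miller, {\em Geometric categories and o-minimal structures}, Duke Math. J. 84 (1996), 497--540.

\bibitem[FFL]{FFL} S. Filip, D. Fisher, B. Lowe, {\em Finiteness of totally geodesic hypersurfaces}, preprint, 2024.

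\bibitem[GV]{GV} G. Grantcharov, M. Verbitsky, {\em Calibrations in hyperk\"ahler geometry}, arXiv:1009.1178.

\bibitem[HL]{HL} R. Harvey, B. Lawson, {\em Calibrated geometries}, Acta Math. 148 (1982), 47--157.

\bibitem[HT]{HT} B. Hassett, Y. Tschinkel, {\em Hodge theory and Lagrangian planes on generalized Kummer fourfolds}, Mosc. Math. J. 13 (2013), 33--56.

\bibitem[KV]{KV} D. Kaledin, M. Verbitsky, {\em Partial resolutions of Hilbert type, Dynkin diagrams, and generalized Kummer varieties}, preprint, 1998.

\bibitem[KN]{KN} S. Kobayashi, K. Nomizu, {\em Foundations of differential geometry}, vol. I, Interscience, 1963.

\bibitem[Kur]{Kur} K. Kurdyka, {\em On a subanalytic stratification satisfying a Whitney property with exponent 1}, Lecture Notes in Math. 1524 (1992), 316--322.

\bibitem[Ku]{Ku} N. Kurnosov, {\em Absolutely trianalytic tori in the generalized Kummer variety}, Adv. Math. 298 (2016), 473--483.

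\bibitem[LS]{LS} M. Lehn, C. Sorger, {\em La singularit\'e de O'Grady}, J. Algebraic Geom. 15 (2006), 753--770.

\bibitem[Li]{Li} A. Lichnerowicz, {\em Applications harmoniques et vari\'et\'es k\"ahl\'eriennes}, Symposia Math. III (1970), 341--402.

\bibitem[LL]{LL} E. Looijenga, V. Lunts, {\em A Lie algebra attached to a projective variety}, Invent. Math. 129 (1997), 361--412.

\bibitem[OG]{OG} K. O'Grady, {\em Desingularized moduli spaces of sheaves on a K3}, J. Reine Angew. Math. 512 (1999), 49--117.

\bibitem[PR]{PR} A. Perego, A. Rapagnetta, {\em Deformation of the O'Grady moduli spaces}, J. Reine Angew. Math. 678 (2013), 1--34.

\bibitem[R]{R} A. Rapagnetta, {\em On the Beauville form of the known irreducible symplectic varieties}, Math. Ann. 340 (2008), 77--95.

\bibitem[SV]{SV} A. Soldatenkov, M. Verbitsky, {\em $k$-symplectic structures and absolutely trianalytic subvarieties in hyperk\"ahler manifolds}, J. Geom. Phys. 92 (2015), 147--156, arXiv:1409.1100.

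\bibitem[V1]{V1} M. Verbitsky, {\em Tri-analytic subvarieties of hyperkaehler manifolds}, GAFA 5 (1995), 92--104, alg-geom/9403006.

\bibitem[V2]{V2} M. Verbitsky, {\em Deformations of trianalytic subvarieties of hyperk\"ahler manifolds}, Selecta Math. 4 (1998), 447--490, alg-geom/9610010.

\bibitem[V3]{V3} M. Verbitsky, {\em Trianalytic subvarieties of the Hilbert scheme of points on a K3 surface}, GAFA 8 (1998), 732--782, alg-geom/9705004.

\bibitem[V4]{V4} M. Verbitsky, {\em Hypercomplex varieties}, Comm. Anal. Geom. 7 (1999), 355--396.

\end{thebibliography}
}
\end{document}
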